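# Deterministic Fully-Dynamic Approximate Distances in Planar Digraphs in $n^{1/2+o(1)}$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a planar digraph on $n$ vertices with edge lengths in $\{0\}\cup[1,W]$. Edges may be deleted, may change length, and may be inserted anywhere as long as the graph stays planar. No embedding is fixed. A query asks for a $(1+\varepsilon)$-approximation of the distance from one vertex to another.

We give a deterministic data structure that takes $\sqrt n\cdot 2^{O(\sqrt{\log n})}\cdot\varepsilon^{-2}\log^2W$ time per operation. The bound is amortised for updates and worst-case for queries.

The previous bound was $\tilde O(n^{2/3})$, obtained by maintaining exact distances. Even for reachability, the best published bound under these updates was $O(n^{0.664})$.

## 1 Introduction

A dynamic distance oracle stores a changing graph and reports distances between its vertices. In planar graphs, exact distances can be maintained in $\tilde O(n^{2/3})$ time per update and query, also when edges are directed [10, 17, 19]. In undirected planar graphs, allowing a factor $1+\varepsilon$ has reduced the time from $\tilde O(n^{2/3})$ [20] to $\tilde O(\sqrt n)$ [2], and then to $n^{o(1)}$ [11].

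For planar digraphs it has been open whether approximate distances can be maintained with an exponent below $2/3$. To our knowledge, the fastest approximate oracle in the literature is the exact one. We lower the exponent to $1/2+o(1)$.

**Theorem 1.** *Let $0<\varepsilon\le1$, $W\ge2$ and $\tau=\sqrt n\cdot 2^{O(\sqrt{\log n})}\cdot\varepsilon^{-2}\log^2W$. After $n^{1+o(1)}$ initialisation time, we can deterministically maintain an initially edgeless digraph on $n$ vertices, with lengths in $\{0\}\cup[1,W]$, in amortised time $\tau$ per update:*

- *$\operatorname{insert}(u,v,\ell)$: add an edge from $u$ to $v$ of length $\ell$, provided that the graph remains planar,*
- *$\operatorname{delete}(u,v)$: remove the edge from $u$ to $v$,*
- *$\operatorname{change}(u,v,\ell)$: give the edge from $u$ to $v$ the length $\ell$.*

*The following query takes worst-case time $\tau$:*

- *$\operatorname{distance}(s,t)$: return a value between $d(s,t)$ and $(1+\varepsilon)d(s,t)$, where $d(s,t)=\infty$ if $s$ cannot reach $t$.*

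For fixed $\varepsilon$ and polynomial $W$, this is within a factor $n^{o(1)}$ of the bound of Diks and Sankowski [6], which applies only to reachability and only in a fixed embedding. Our oracle reports values, not paths, and we do not claim a matching lower bound. We next place the result among earlier work.

**Dynamic planar reachability.** Any approximate distance oracle decides reachability. For that problem, Subramanian [23] obtained $\tilde O(n^{2/3})$ time in 1993. For general planar updates, this stood until Karczmarz and Włodarczyk [18] gave a randomised structure with amortised time $O(n^{0.664})$ in 2026. They also obtained the exponent $0.49$ when all operations are known in advance.

**Directed distances.** Thorup [24] gave near-optimal static approximate oracles for planar digraphs. Boneh et al. [3] recently handled one failed vertex. Das, Probst Gutenberg and Wulff-Nilsen [5] maintain exact distances in $\tilde O(\sqrt n)$ time when the length changes are known in advance or are all decreases. The conditional lower bounds of Abboud and Dahlgaard [1] concern exact distances.

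The fastest undirected oracles repeatedly replace part of the graph by a small planar graph with nearly the same distances [4, 11]. For digraphs, a planar replacement on $k$ terminals may need $\Omega(k^2)$ vertices just to preserve reachability [18]. Our replacements are therefore not planar, and the main difficulty is to compress them again.

**Techniques.** We start from the idea behind the dynamic biconnectivity structure of Holm, van der Hoog and Rotenberg [15], which builds on tree-cotree decompositions [7] and edge bundles [14]. They decompose an embedded graph into clusters along a spanning tree. Everything outside a cluster lies in at most two of its faces, and the edges leaving it form a constant number of paths in the cotree. A tree path, the *spine*, joins the two faces and distinguishes a northern from a southern side.

We use each of these facts. By keeping the relevant cotree paths short, we give every cluster $O(\sqrt n)$ outgoing edges. The two faces place the cluster on an annulus, and the spine tells us how to build the cyclic covers of that annulus. Our main new tool takes *any* digraph that approximates the boundary distances of the double cover. In near-linear time, it returns a small digraph that approximates the boundary distances of the annulus itself.

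Several ingredients are classical. Hierarchies of certificates appear in [6, 8], and combining breadth-first levels with fundamental cycles goes back to Lipton and Tarjan [22]. Exchanging the ends of crossing paths is the Monge argument of [10], and differences of distances were used for compression by Li and Parter [21]. Separating by short paths, one scale at a time, follows Thorup [24]. Cyclic double covers were used for directed surface graphs by Erickson [9].

## 2 Preliminaries

Arithmetic on lengths takes constant time. We assume $\varepsilon\ge1/n$ and $\log W\le n$, since otherwise Dijkstra's algorithm proves Theorem 1. The notation $O^*(\cdot)$ hides a factor $2^{O(\sqrt{\log n})}$. The size $|H|$ of a graph is its number of vertices plus edges. Connectivity, trees and embeddings ignore edge directions.

**Changing embeddings.** A *flip* cuts out a subgraph that is attached at one or two vertices, around each of which its edges are consecutive. It then glues the subgraph back at the same vertices, possibly mirrored.

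**Lemma 1** (Holm and Rotenberg [16]). *An embedding of an initially edgeless planar graph can be maintained deterministically under deletions and planarity-preserving insertions in $O(\log^3n)$ amortised time. A deletion only removes its edge. An insertion performs amortised $O(\log n)$ flips, specified by their corners, and then adds its edge to the embedding.*

**Degree reduction.** We apply Lemma 1 to the simple undirected graph underlying the input. We replace each vertex by a path with one copy per incident edge, in the cyclic order of the embedding. This gives an embedded graph $G$ with maximum degree three and at most $6n$ vertices. Each edge of $G$ has a length in each direction, which may be $\infty$.

An *elementary operation* on $G$ inserts an edge while keeping the embedding planar, deletes an edge, changes the lengths of an edge, or mirrors a connected component. A flip takes $O(1)$ elementary operations: we cut the paths at its corners, mirror $O(1)$ components if required, and reconnect the paths in the new order. Each update of the input thus causes amortised $O(\log n)$ elementary operations.

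We give the path edges, and all input edges of length zero, the length $\varepsilon/(24n)$. This increases distances by at most $\varepsilon/4$. It now suffices to approximate distances in $G$ within $1+\varepsilon/2$, and to replace answers below $1$ by $0$. Queries involving an isolated input vertex are trivial.

**Midpoints.** We mark a *midpoint* on every edge of $G$ and divide its lengths equally between its two halves. Midpoints do not count as vertices of $G$. After rescaling, all finite lengths of halves lie between $1$ and $O(nW/\varepsilon)$.

**Euler tours.** We maintain a spanning forest $T$ of $G$. The *cut* of $e\in T$ is the set of edges of $G$ whose endpoints are joined in $T$ by a path through $e$.

Walking around a tree of $T$ in the embedding, we pass both sides of each tree edge and both ends of each non-tree edge. We store this *Euler tour* in a balanced search tree with reversal bits. Comparing positions then takes $O(\log n)$ time, as does updating the tour after a link, a cut or an elementary operation.

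**Clusters.** Since $G$ has bounded degree, we can use topology trees in place of the top trees of [15].

**Lemma 2** (Frederickson [12]). *For a forest of maximum degree three, one can maintain $O(\log n)$ nested partitions of its vertices into connected clusters, in $O(\log n)$ time per link or cut. The lowest level consists of single vertices and the highest of whole trees. Each cluster above the lowest level is the union of at most two clusters of the level below. A cluster with more than one vertex has at most two outgoing tree edges.*

A cluster with more than one vertex is a *point cluster* if it has one outgoing tree edge, and a *path cluster* if it has two.

**Certificates.** A *piece* is a digraph $P$ with non-negative lengths and a set of *terminals*. Let $H$ be a digraph with non-negative lengths that contains these terminals. It is *sound* if $d_H(x,y)\ge d_P(x,y)$ for all terminals $x,y$. It is a *$\delta$-certificate* if in addition $d_H(x,y)\le(1+\delta)d_P(x,y)$ for all terminals $x,y$. When we take unions of such graphs, their non-terminal vertices stay distinct.

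**Annuli and covers.** A piece is *annular* if it is drawn without crossings on a closed annulus and meets the two boundary circles exactly in its terminals. Opposite edges may share a curve.

Cut the annulus along an arc between its circles, and glue $q$ copies, the *sheets*, in a cycle. This gives the *$q$-fold cover* $P^q$. It is an annular piece whose terminals are the lifts of the terminals of $P$, and $(P^q)^2=P^{2q}$. Walks of $P^q$ project to walks of $P$. A walk of $P$ can be lifted with any prescribed lift of its first vertex, or of its last vertex. Both operations preserve length.

**Observation 1.**

1. *A union of sound graphs for $P$ is sound.*
2. *Let $P$ be a union of edge-disjoint pieces that meet only in common terminals, and let each terminal of $P$ be a terminal of one of them. The union of $\delta$-certificates of these pieces is a $\delta$-certificate of $P$.*
3. *Identifying the lifts of each terminal in a $\delta$-certificate of $P^q$ gives a $\delta$-certificate of $P$.*

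*Proof.* For the lower bounds, split a walk at the terminals it visits and use the triangle inequality. For the upper bound in (2), split a shortest path where it passes from one piece to another. For the upper bound in (3), lift a shortest path. ∎

**Lemma 3.** *Let $x_1,x_2,x_3,x_4$ be terminals in this cyclic order on one circle of an annular piece. Let $Y$ be a connected subgraph containing $x_1$ and $x_3$. Ignoring directions:*

1. *$Y$ shares a vertex with every walk between $x_2$ and $x_4$.*
2. *Given walks from $x_2$ and from $x_4$ to the other circle, $Y$ shares a vertex with at least one of them.*

*Proof.* Fill the other circle with a disc, so that the annulus becomes a disc. Statement (1) follows from the Jordan curve theorem. For (2), connect the ends of the two walks through the interior of the added disc, which $Y$ avoids, and argue in the same way. ∎

## 3 Dynamic distance queries and structure

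Our data structure is the cluster hierarchy with two invariants. The first limits the number of edges leaving a cluster. The second specifies what a cluster stores.

**Invariant 1.** *The cut of every edge of $T$ has $O(\sqrt n)$ edges.*

For a cluster $\nu$, the piece $P_\nu$ consists of the vertices of $\nu$ and all half edges incident to them. Its terminals are the midpoints of the edges with exactly one endpoint in $\nu$. Let $k(\nu)$ be their number. The *spine* of a path cluster is the tree path in $P_\nu$ between the midpoints of its two outgoing tree edges.

The next lemma is our version of the designated faces of [15].

**Lemma 4.** *For a point or path cluster $\nu$, the piece $P_\nu$ has an annular drawing, and $k(\nu)=O(\min\{|\nu|,\sqrt n\})$. The spine of a path cluster joins the two circles. The terminals can be sorted along the circles by comparisons in the Euler tour.*

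*Proof.* Each outgoing tree edge leads to a subtree disjoint from $\nu$. Every edge leaving $\nu$ ends in one of these subtrees, so it belongs to the cut of the corresponding tree edge. Invariant 1 and the degree bound give the bound on $k(\nu)$.

Draw the component on the sphere, and erase all non-tree edges with no endpoint in $\nu$. Remove a thin open neighbourhood of each outside subtree. Each neighbourhood is a disc. Every edge leaving $\nu$ meets the boundary of one such disc once, and we place its midpoint there. The order along the boundary is that of the Euler tour around the subtree. The spine joins the two boundaries by construction.

A point cluster has only one outside subtree. In this case we remove a second small disc next to the first, so that some arc between the two circles avoids the drawing. ∎

**Northern and southern sheets.** For a point cluster, $P_\nu^q$ consists of $q$ disjoint copies of $P_\nu$.

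For a path cluster, we name the two sides of the spine *north* and *south*, and cut the annulus along the spine. Then $P_\nu^q$ has a vertex $(x,i)$ for each vertex or midpoint $x$ of $P_\nu$ and each $i\in\mathbb Z_q$. A half edge that leaves a spine vertex $x$ to the south and ends at $y$ joins $(x,i)$ to $(y,i-1)$. Every other half edge joins copies with equal index.

Exchanging the names north and south gives the same graph, after replacing $i$ by $-i$ on the spine and by $-i-1$ elsewhere. In particular, mirroring a component changes none of these graphs. A path cluster records its choice of north by pointing to one side of an outgoing tree edge in the Euler tour.

### 3.1 The data structure

Let $h=\lceil\sqrt{\log n}\rceil$. We use only every $h$-th level of the hierarchy and call these levels *tiers* $0,\dots,D$, where $D=O(\sqrt{\log n})$. Tier $0$ consists of single vertices. Repeating the highest level if necessary, tier $D$ consists of whole components. A cluster in tier $j\ge1$ is the union of at most $2^h$ *children* in tier $j-1$.

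For a sufficiently large constant $c$, set
$$q_j=2^{D-j},\qquad \delta_j=16^{\,j-D}\cdot\frac{\varepsilon}{c\log n}.$$
Then $q_j=O^*(1)$ and $1/\delta_j=O^*(1/\varepsilon)$.

**Invariant 2.** *Every point or path cluster $\nu$ in tier $j$ stores a $\delta_j$-certificate of $P_\nu^{q_j}$ of size $O^*(k(\nu)\,\varepsilon^{-1}\log W)$.*

The piece of a single vertex has constant size and is used directly. A whole component has no terminals and stores nothing.

**Lemma 5.** *Given both invariants, distances in $G$ can be approximated within $1+\varepsilon/2$ in $O^*(\sqrt n\,\varepsilon^{-1}\log W)$ time.*

*Proof.* If $s$ and $t$ lie in different trees, we return $\infty$. Otherwise, consider the clusters containing $s$ or $t$, and collect those of their children that contain neither. Together with $\{s\}$ and $\{t\}$, these $O(2^hD)$ clusters partition the component.

Observation 1(3) gives a $\delta_D$-certificate for each of their pieces. Declare $s$ and $t$ to be terminals of their own pieces. By Observation 1(2), Dijkstra's algorithm on the union gives the required answer. ∎

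## 4 Summary of the remaining argument

Section 5.1 maintains Invariant 1. We take a breadth-first tree of the dual as our cotree and set aside $O(\sqrt n)$ edges. Deletions then only merge faces, and the relevant cotree paths stay short.

For Invariant 2, we glue the certificates of the children of a cluster and compress the result. The compression treats each distance scale $\Delta$ separately.

Section 5.2 fixes one source $a_0$ and handles all targets $b$ near it. For any other source $a$, we describe the differences $d(a,b)-d(a_0,b)$ by a few intervals of targets. On a circle, the two ends of an interval do not determine which arc it occupies. The double cover resolves this ambiguity.

Section 5.3 shows that, after a constant number of such steps, the remaining pairs fall into independent subproblems of half the size. We never compute the planar paths that separate these subproblems; they appear only in the analysis.

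Each compression multiplies the error by a constant and halves the number of sheets. This is why we use only $O(\sqrt{\log n})$ tiers. Section 5.4 combines these results. Section 6 proves a shortest-path subroutine that does not involve planarity.

## 5 Dynamic maintenance of our cluster hierarchy

### 5.1 A spanning forest with small cuts

Let $\sigma=\lceil\sqrt n\rceil$. A *phase* lasts for $\sigma$ edge insertions and deletions in $G$.

**Theorem 2.** *Invariant 1 can be maintained by choosing a new forest in $O(n\log n)$ time at the start of each phase. Within a phase, each elementary operation takes $O(\sqrt n\log n)$ time and causes $O(1)$ links and cuts in $T$.*

*Proof.* **Choosing the forest.** We treat each component $G_0$ at the start of the phase separately. All faces in this proof refer to its drawing at that time.

Run a breadth-first search in the dual of $G_0$, and call the depth of a face its *level*. An edge has *class $i$* if its two faces have levels $i$ and $i+1$. Choose a residue $r$ such that at most a $1/\sigma$ fraction of the edges have a class congruent to $r$ modulo $\sigma$. These edges are *loose*, as are all edges inserted during the phase. The others are *firm*. At all times, $G$ has $O(\sqrt n)$ loose edges.

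A *region* is a face of the graph of surviving firm edges. Equivalently, it is a maximal set of faces of $G_0$ connected across loose or deleted edges of $G_0$. Its level is the least level of its faces. Each region of positive level has a *parent edge*: the breadth-first parent edge of one of its faces of least level.

A parent edge leads to a region of smaller level. Hence the parent edges form a spanning tree of the dual of the firm graph, our cotree. By planar duality, the other firm edges form a spanning forest $F$ of the firm graph. Moreover, the cut of $e\in F$ in the firm graph consists of $e$ and the cotree path between the regions on its two sides. We extend $F$ to $T$ using loose edges.

**Bounding the cuts.** The endpoints of a firm edge are joined by a path in $F$. So the cut of a loose tree edge contains only loose edges. For $e\in F$, it suffices to show that its cotree path has at most $2\sigma$ edges.

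Let $f$ and $g$ be the faces of $G_0$ beside $e$. Let $i$ be the largest integer congruent to $r$ that is smaller than both their levels. As $e$ is firm, both levels are at most $i+\sigma$. If $i<0$, both regions reach the root within $\sigma$ parent edges.

Otherwise, consider the subgraph of the dual of $G_0$ induced by the levels above $i$. Let $U$ be its component containing $f$ and $g$. The faces outside $U$ are also connected: those of level at most $i$ are connected to the root, and every other component is adjacent to them. Thus the edges leaving $U$ form a minimal dual cut, which is a cycle of $G_0$.

All edges of this cycle have class $i$ and are loose. Since degrees are at most three, consecutive edges of the cycle share a face. Hence all faces beside the cycle lie in a single region $\varphi$.

Any other region that meets $U$ is contained in $U$, and its parent edge leads to a region that again meets $U$. Levels strictly decrease along parent edges. The regions of $f$ and $g$ therefore both reach $\varphi$ within $\sigma$ steps.

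**Updates.** We store the regions in a union-find structure. An inserted edge enters $T$ if it joins two trees.

Suppose that a firm edge $e$ between two different regions is deleted. We merge the regions and discard the parent edge $e'$ of the one with larger level, breaking ties arbitrarily. If $e$ was a parent edge, then $e'=e$ and $F$ is unchanged. Otherwise $e'$ replaces $e$ in both $F$ and $T$.

Any other deleted edge is loose or is a bridge of the firm graph. If it lies in $T$, we remove it and scan the loose edges for a replacement. Length changes and mirroring do not affect $T$. ∎

### 5.2 A source $a_0$ and the targets near it

This subsection and the next prove the following theorem.

**Theorem 3.** *Let $P$ be an annular piece with $k\ge2$ terminals, in which all finite distances between distinct terminals lie in $[1,\Lambda]$, where $\Lambda\ge2$. Let $0<\delta\le1/(2\lceil\log_2k\rceil+2)$. Suppose we are given a $\delta$-certificate $H$ of $P^2$ of size $m$, the cyclic orders of the terminals of $P^2$, and their projections to $P$.*

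*In $O(m\,\delta^{-1}\log^4m\log\Lambda)$ time we can compute a $14\delta$-certificate of $P$ of size $O(k\,\delta^{-1}\log^2k\log\Lambda)$.*

The algorithm does not have access to $P$, and $H$ need not be planar.

We write $d$ for distance in $P$. For each terminal $x$ of $P$, we add two vertices to $H$. The vertex $x^+$ has zero-length edges to both lifts of $x$, and $x^-$ has zero-length edges from both lifts. Put $\hat d(a,b)=d_H(a^+,b^-)$. Lifting and projecting walks gives
$$d(a,b)\le\hat d(a,b)\le(1+\delta)\,d(a,b).\tag{1}$$

**Definition 1.** An *instance of radius $R$* is a triple $(A,B,H')$. Here $A$ and $B$ are sets of terminals of $P$, the *sources* and *targets*. The graph $H'\subseteq H$ contains $a^+$ for each $a\in A$, contains $b^-$ for each $b\in B$, and contains every walk of $H$ of length at most $R$ from such an $a^+$ to such a $b^-$.

Fix a scale $\Delta$. A sound graph $Z$ *serves* a pair $(a,b)$ if either $d(a,b)>\Delta$ or $d_Z(a,b)\le d(a,b)+7\delta\Delta$. We use the following subroutine, which we prove in Section 6.

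**Theorem 4.** *Let $H$ be any digraph of size $m$ with non-negative lengths. Let $y_1,\dots,y_p$ be distinct vertices with offsets $o_1,\dots,o_p\ge0$, and let $M\ge\eta>0$. For $0\le j\le p$, define*
$$f_z(j)=\min\Big\{M,\ \min_{i\le j}\big(d_H(z,y_i)+o_i\big)\Big\}.$$
*In $O(m(M/\eta)\log^3m)$ total time we can list, for every vertex $z$, the steps of a non-increasing function $g_z$ with $f_z\le g_z\le f_z+\eta$.*

**Lemma 6.** *Let $(A,B,H')$ be an instance of radius $R\in[(1+\delta)\Delta,\,2\Delta]$. Let $a_0\in A$ and $B_0=\{b\in B:\hat d(a_0,b)\le R\}$. In $O(|H'|\,\delta^{-1}\log^3m)$ time we can build a sound graph of size $O((|A|+|B|)\,\delta^{-1}\log k)$ that serves every pair in $A\times B_0$.*

*Proof.* Put $\eta=2\delta\Delta$. Since $\delta\le1/4$, we have $\eta\le\Delta/2$. One run of Dijkstra's algorithm in $H'$ finds $B_0$ and the values $v(b)=\hat d(a_0,b)$ for $b\in B_0$. By (1),
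$$v(b)-\eta\le d(a_0,b)\le v(b)\le2\Delta.\tag{2}$$

Fix one lift $\tilde a$ of each $a\in A$. Lifts of sources or targets that are missing from $H'$ are added as isolated vertices.

Divide the terminals on each circle of $P^2$ into two consecutive *halves*, each containing one lift of every terminal of the corresponding circle of $P$. On the circle that contains the lifts of $a_0$, let each half start with such a lift. We carry out the following construction for each of the four halves and take the union.

**Finding intervals.** Let $y_1,\dots,y_p$ be the lifts of members of $B_0$ in this half, in order, and let $b_i$ be the projection of $y_i$. Consider a source $a\in A$ and a multiple $t$ of $\eta$ in $[-2\Delta,3\Delta]$. Call an index $i$ a *witness* for $(a,t)$ if
$$d_{H'}(\tilde a,y_i)\le v(b_i)+t.$$

Apply Theorem 4 to $H'$ with $o_i=2\Delta-v(b_i)$ and $M=6\Delta$. Let $l(a,t)$ be the least $j$ with $g_{\tilde a}(j)\le2\Delta+t$. A second application, with the order of the $y_i$ reversed, symmetrically gives a greatest index $r(a,t)$. Put $I(a,t)=[l(a,t),r(a,t)]$, which is empty if an end is undefined or $l(a,t)>r(a,t)$. Since $2\Delta+t<M$, these intervals have two properties:

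- (a) If $j\in I(a,t)$, then there are witnesses $i$ and $i'$ with $i\le j\le i'$.
- (b) If $d_{H'}(\tilde a,y_j)\le v(b_j)+t-\eta$, then $j\in I(a,t)$.

**Every index in an interval is safe.** We claim that
$$d(a,b_j)\le v(b_j)+t+\eta\qquad\text{for all }j\in I(a,t).\tag{3}$$

Take witnesses $i\le j\le i'$. Since $H$ is sound for $P^2$, there are paths in $P^2$ from $\tilde a$ to $y_i$ and to $y_{i'}$, of lengths at most $v(b_i)+t$ and $v(b_{i'})+t$. Let $Y$ be their union. Let $Q$ be a shortest path from $a_0$ to $b_j$ in $P$.

We show that $Y$ meets a lift of $Q$. This is immediate if $j\in\{i,i'\}$, so assume $i<j<i'$.

**Case 1: $a_0$ and $b_j$ lie on the same circle.** The lift of $Q$ that ends at $y_j$ starts at the first terminal of a half. That terminal either equals $y_i$, and so lies in $Y$, or lies outside the arc from $y_i$ to $y_{i'}$. In the latter case, Lemma 3(1) applies.

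**Case 2: they lie on different circles.** The second lift of $b_j$ is in the other half, so it lies outside the arc from $y_i$ to $y_{i'}$. The two lifts of $Q$ join the two lifts of $b_j$ to the other circle. Lemma 3(2) applies.

Now project to $P$. For some $b^*\in\{b_i,b_{i'}\}$, the path $Q$ meets a walk from $a$ to $b^*$ of length at most $v(b^*)+t$. Exchanging their ends at a common vertex gives
$$d(a,b_j)+d(a_0,b^*)\le v(b^*)+t+v(b_j).$$
By (2), $d(a_0,b^*)\ge v(b^*)-\eta$. This proves (3).

**Building the graph.** As in [18], we encode intervals by a segment tree. Build a balanced binary tree whose leaves are the terminals $b_1,\dots,b_p$. For a node $J$, let $v(J)$ be the least value of $v$ on its leaves. Add an edge from $J$ to each child $J'$, of length $v(J')-v(J)\ge0$.

For each $(a,t)$, partition $I(a,t)$ into the leaf sets of $O(\log k)$ nodes. Add an edge from $a$ to each such node $J$, of length $v(J)+t+\eta$. This length is non-negative, by (3) applied to the leaf attaining $v(J)$.

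A walk between two terminals with no terminal in its interior leads from some $a$ to some $b_j$ with $j\in I(a,t)$, and has length $v(b_j)+t+\eta$. By (3), the graph is sound. There are $O(1/\delta)$ values of $t$, and $M/\eta=3/\delta$, which gives the size and time bounds.

**All pairs are served.** Let $(a,b)\in A\times B_0$ with $d(a,b)\le\Delta$. Lift a shortest path from $a$ to $b$ so that it starts at $\tilde a$. It ends at some $y_j$ in one of the halves. Since $R\ge(1+\delta)\Delta$, Definition 1 gives
$$x:=d_{H'}(\tilde a,y_j)\le d(a,b)+\delta\Delta.$$
Let $t$ be the least multiple of $\eta$ that is at least $x-v(b)+\eta$. Then $t\in[-2\Delta,3\Delta]$, and (b) gives $j\in I(a,t)$. Our graph thus has a walk from $a$ to $b$ of length
$$v(b)+t+\eta\le x+3\eta\le d(a,b)+7\delta\Delta.\qquad∎$$

Reversing all edges gives the symmetric statement: for $b_0\in B$, we can serve all pairs $(a,b)\in A\times B$ with $\hat d(a,b_0)\le R$.

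### 5.3 Splitting the remaining pairs

**Lemma 7.** *Let $(A,B,H')$ be an instance of radius $(1+\delta)R$ with $w=|A\cup B|\ge8$. In $O(|H'|\log m)$ time we can find $O(1)$ pivots $(a_0,b_0)\in A\times B$ and a family of instances of radius $R$ with the following properties.*

*Call a target $b$ settled if $\hat d(a_0,b)\le(1+\delta)R$ for some pivot. Call a source $a$ settled if $\hat d(a,b_0)\le(1+\delta)R$ for some pivot. Then:*

1. *The graphs of the new instances are vertex-disjoint subgraphs of $H'$.*
2. *If a source $a$ and a target $b$ are unsettled and $\hat d(a,b)\le R$, then they are a source and a target of the same new instance.*
3. *Each new instance has at most $w/2$ terminals.*

A terminal in $A\cap B$ is settled separately in its two roles.

*Proof.* Call a pair $(a,b)\in A\times B$ *short* if $\hat d(a,b)\le R$. For the analysis, fix a shortest path in $P$ for each short pair. By (1), it has length at most $R$.

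**Choosing pivots.** Divide $A\cup B$ into at most ten *groups*, each consisting of at most $\lceil w/8\rceil$ terminals that are consecutive on one circle. For each ordered pair $(I,J)$ of distinct groups, consider the short pairs with one end in $I$ and the other in $J$, in either direction. If there are any, choose as pivots one whose end in $I$ comes first and one whose end in $I$ comes last.

To find them, run Dijkstra's algorithm forwards from all sources in $J$ at once, and backwards from all targets in $J$ at once. Two more runs per pivot find the settled sources and targets.

**Forming instances.** Call a walk in $H'$ *live* if it has length at most $R$ and leads from $a^+$ to $b^-$ for an unsettled source $a$ and an unsettled target $b$. In that case, also call the pair $(a,b)$ live.

We keep the edges that lie on live walks. They are identified by one forward search from all unsettled sources and one backward search from all unsettled targets. Each connected component of the kept edges becomes an instance, with the sources $a$ and targets $b$ for which it contains $a^+$ and $b^-$. Every live walk lies in one component. Hence these are instances of radius $R$, and (1) and (2) hold.

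**The terminals of an instance are connected in $P$.** Suppose that live walks for $(a,b)$ and $(a',b')$ share a vertex. Exchanging their ends gives two walks of total length at most $2R$. So at least one of $(a,b')$ and $(a',b)$ is live.

It follows that the sources and targets of a new instance are connected in the bipartite graph of its live pairs. The union $Y$ of the fixed paths of those pairs is therefore a connected subgraph of $P$ containing all terminals of the instance.

**$Y$ avoids the paths of the pivots.** If the path of a live pair $(a,b)$ met the path of a pivot $(a_0,b_0)$, exchanging ends would give
$$d(a_0,b)+d(a,b_0)\le2R.$$
One of the two terms would be at most $R$. By inequality (1), $a$ or $b$ would be settled, a contradiction.

**Counting terminals.** We show that the terminals of a new instance lie in at most two groups. This proves (3), since $2\lceil w/8\rceil\le w/2$.

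If no live pair of the instance joins two groups, its terminals lie in one group. Otherwise, choose a live pair of the instance with ends in distinct groups $I$ and $J$, on different circles if possible. Suppose that the instance has a terminal $z\notin I\cup J$.

If $I$ and $J$ lie on the same circle, then no live pair of the instance joins the two circles, so $z$ lies on that circle too. If they lie on different circles, we name them so that $z$ is on the circle of $I$.

Let $x$ be the end of the chosen pair in $I$. Let $Q_1,Q_2$ be the paths of the two pivots for $(I,J)$, with ends $x_1,x_2\in I$. By the choice of pivots, and because $Y$ avoids both paths, $x$ lies strictly between $x_1$ and $x_2$ in $I$. Thus $x_1,x,x_2,z$ appear in this cyclic order.

**Case 1: $J$ is on the other circle.** By Lemma 3(2), $Y$ meets $Q_1$ or $Q_2$.

**Case 2: $J$ is on the same circle.** If $z$ lies after $I$ and before $J$, the ends of $Q_2$ separate $x$ from $z$ on the circle. Otherwise the ends of $Q_1$ do. By Lemma 3(1), $Y$ meets one of these paths.

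Both cases are contradictions. ∎

*Proof of Theorem 3.* Fix a scale $\Delta$. Let $L=\lceil\log_2k\rceil$ and $R_i=(1+\delta)^{L+1-i}\Delta$. By the bound on $\delta$, we have $(1+\delta)\Delta\le R_i\le2\Delta$ for $0\le i\le L$.

We recurse, starting from $H$ with every terminal as both a source and a target. An instance at depth $i$ has radius $R_i$.

- If it has fewer than eight terminals, we output an edge of length $d_{H'}(a^+,b^-)$ from each source $a$ to each target $b$, whenever this length is finite.
- Otherwise we apply Lemma 7 with $R=R_{i+1}$. For each pivot $(a_0,b_0)$, we apply Lemma 6 to $a_0$ and its reversed form to $b_0$, both with radius $R_i$, and output the resulting graphs. We then recurse on the new instances.

The number of terminals halves in each step, so the depth is at most $L$.

A pair with $d(a,b)\le\Delta$ has $\hat d(a,b)\le R_i$ at every depth. It therefore stays within one instance until one of its ends is settled or the recursion stops. In both cases it is served.

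The instances at one depth have disjoint graphs, disjoint sets of sources and disjoint sets of targets. One scale thus takes $O(m\,\delta^{-1}\log^4m)$ time and has output size $O(k\,\delta^{-1}\log^2k)$.

Let $Z$ be the union of the outputs for $\Delta=1,2,4,\dots,2^{\lceil\log_2\Lambda\rceil}$, together with all terminals. It is sound by Observation 1(1). For distinct terminals at finite distance, choose $\Delta$ with $d(a,b)\le\Delta<2d(a,b)$. Then
$$d_Z(a,b)\le d(a,b)+7\delta\Delta\le(1+14\delta)\,d(a,b).\qquad∎$$

### 5.4 Proving our main theorem

*Proof of Theorem 1.* Theorem 2 maintains Invariant 1, and Lemma 5 answers queries. It remains to maintain Invariant 2.

**Computing one certificate.** Let $\nu$ be a point or path cluster in tier $j$ whose children satisfy Invariant 2. Put $q=q_{j-1}=2q_j$. The pieces of the children partition the half edges of $P_\nu$ and meet only in common terminals. We find a $\delta_{j-1}$-certificate for the part of $P_\nu^q$ above each child $\mu$.

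**Case 1: $\mu$ is a single vertex.** We build its $q$ lifts explicitly.

**Case 2: $\mu$ has several vertices, none on the spine of $\nu$.** This includes the case that $\nu$ is a point cluster. The part above $\mu$ consists of $q$ disjoint copies of $P_\mu$. We use $q$ copies of the certificate given by Observation 1(3).

**Case 3: $\mu$ has several vertices and meets the spine of $\nu$.** Two spine edges leave $\mu$, so $\mu$ is a path cluster whose spine is a subpath of that of $\nu$. By the description of sheets in Section 3, the part above $\mu$ is $P_\mu^q$. We use its stored certificate, renumbering the sheets if $\mu$ and $\nu$ disagree about north.

The children and the tree edges between them form a tree with at most $2^h$ nodes, from which we read off the cases. The two sides of the spine correspond to the two parts of the Euler tour between the outgoing tree edges of $\nu$. Comparisons in the tour therefore decide which side each edge leaves from, and whether a child agrees with $\nu$ about north.

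By Observation 1(2), the union of these graphs is a $\delta_{j-1}$-certificate of $P_\nu^q=(P_\nu^{q_j})^2$. Its size is $O^*(\kappa\,\varepsilon^{-1}\log W)$, where $\kappa=\sum_\mu k(\mu)$. Lemma 4 gives the order of the terminals of $P_\nu$, and repeating it sheet by sheet gives their order in the cover.

We apply Theorem 3 to $P_\nu^{q_j}$ with $\delta=\delta_{j-1}$ and $\Lambda=O(q_jn^2W/\varepsilon)$. Its condition on $\delta$ holds by the choice of $c$. Since $14\delta_{j-1}\le\delta_j$, the result satisfies Invariant 2. The time is $O^*(\kappa\,\varepsilon^{-2}\log^2W)$, and $\kappa=O^*(\sqrt n)$.

**Elementary operations.** The graph $P_\nu^{q_j}$ is determined by the vertices of $\nu$, their incident edges and lengths, which of those edges lie in $T$, and their cyclic orders up to mirroring. A stored certificate stays valid while these data are unchanged. In particular, mirroring a component invalidates no certificate.

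After any other elementary operation, we update $T$, the Euler tour and the hierarchy. We mark the clusters modified by Lemma 2. We also mark the endpoints of the $O(1)$ edges that were inserted, deleted, changed in length, or moved into or out of $T$. Finally, we mark all ancestors of marked clusters.

There are $O(\log^2n)$ marked clusters. Recomputing their certificates in order of increasing tier takes $O^*(\sqrt n\,\varepsilon^{-2}\log^2W)$ time.

**Starting a phase.** We rebuild the forest, the hierarchy and all certificates. Within one tier, the values $\kappa$ sum to $O(n)$. Rebuilding therefore takes $O^*(n\,\varepsilon^{-2}\log^2W)$ time, which we charge to the $\sigma$ insertions and deletions of the preceding phase. The first phase starts without edges and needs no certificates.

Each update of the input causes amortised $O(\log n)$ elementary operations, and the theorem follows. ∎

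## 6 Distances to a growing set of targets

It remains to prove Theorem 4. The proof is a divide-and-conquer argument of the kind used by Thorup [24] and for offline incremental shortest paths [13].

*Proof of Theorem 4.* By repeating the last target, assume that $p=2^\lambda$ with $\lambda\ge1$. Put $\gamma=\eta/\lambda$. Each $f_z$ is non-increasing. We set $g_z(0)=M$ and compute $g_z(p)=f_z(p)$ by one backward run of Dijkstra's algorithm. Every value that we assign will be at least the true value; we call the excess its *error*.

We process the dyadic intervals $(i,j)$ with $j-i\ge2$ depth-first. A call at depth $e$ receives a set $S$ of vertices and satisfies two conditions:

- For $z\in S$, the values $g_z(i)\ge g_z(j)$ are assigned and have error at most $e\gamma$.
- Every vertex outside $S$ has a single *frozen* value for all indices strictly between $i$ and $j$, with error at most $e\gamma$.

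The first call has depth $0$ and receives all vertices. We keep the current frozen values in an array.

A call first freezes each $z\in S$ with $g_z(i)-g_z(j)\le\gamma$ at the value $g_z(i)$. For $i<x<j$ we have
$$f_z(x)\le f_z(i)\le g_z(i)\le g_z(j)+\gamma\le f_z(x)+(e+1)\gamma,$$
so the error is at most $(e+1)\gamma$. Let $S'$ be the rest of $S$. If $S'$ is empty, the call ends.

Otherwise let $x=(i+j)/2$. For each $z\in S'$ we compute the minimum of:

- the value $M$,
- the length of a path within $S'$ from $z$ to some $y_r$ with $r\le x$, plus $o_r$, and
- the length of a path from $z$ whose only vertex outside $S'$ is its last, plus the frozen value of that vertex.

This takes one backward run of Dijkstra's algorithm on the edges with tails in $S'$. The result is at least $f_z(x)$, by the triangle inequality. It is at most $f_z(x)+(e+1)\gamma$, as we see by following an optimal path until it first leaves $S'$.

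We let $g_z(x)$ be the point of $[g_z(j),g_z(i)]$ closest to this result. Both bounds are preserved, because $g_z(i)\ge f_z(x)$ and $g_z(j)\le f_z(x)+e\gamma$. We then recurse on $(i,x)$ and $(x,j)$ with the set $S'$.

Every call has depth less than $\lambda$, so all errors are at most $\lambda\gamma=\eta$. Each $g_z$ is non-increasing and takes values in $[0,M]$. It therefore drops by more than $\gamma$ on at most $M/\gamma$ intervals of any one depth, and only on these does $z$ belong to $S'$. The total time is $O(m\,\lambda\,(M/\gamma)\log m)=O(m(M/\eta)\log^3m)$. ∎
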